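\documentclass[11pt,twoside]{article}
\usepackage{amsmath,amsfonts,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cX}{\mathcal X}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fp}{\mathfrak p}
\newcommand{\gL}{\Lambda}
\newcommand{\gl}{\lambda}
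\newcommand{\vt}{\vartheta}
\newcommand{\ee}{\mathrm e}
\newcommand{\bm}{\mathbf m}
\newcommand{\bn}{\mathbf n}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Nilp}{Nilp}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}

\begin{document}

\title{Regularity of a D-module with nilpotent\\ characteristic variety}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Abstract}
We prove a maximum principle for the irregularity of a holonomic microdifferential module: the exponents of highest order stay bounded at the singular points of the characteristic variety. We deduce that a twisted $\cD$-module on the moduli stack of parabolic $G$-bundles on a curve is regular holonomic as soon as its characteristic variety lies in the global nilpotent cone. This holds at every complex level. An example shows that exponents of lower order may be unbounded.

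{\def\thefootnote{\relax}
\footnote{\hskip-0.6cm
{\it Mathematics Subject Classification\/}: 35A27, 32C38, 14D24.\newline
{\it Key words\/}: D-modules, irregularity, microlocal, global nilpotent cone.}}

\section*{Introduction}

This paper answers a question from the geometric Langlands program. Let $\Bun_G$ be the stack of principal bundles, under a reductive group $G$, on a complex projective curve. If the characteristic variety of a twisted $\cD$-module on $\Bun_G$ lies in the global nilpotent cone, is the module regular?

Without twisting the answer is known. Beilinson and Drinfeld \cite{BD} conjectured the regularity of Hecke eigensheaves. Arinkin, Gaitsgory, Kazhdan, Raskin, Rozenblyum and Varshavsky \cite{AGKRRV} proved it for all modules with nilpotent characteristic variety. Their proof rests on the Hecke operators, which degenerate at other levels and are trivial at an irrational one. In the quantum theory, regularity is made part of the definition of the nilpotent category (see \cite{BOG}). For bundles with parabolic structure, the regularity of eigensheaves is stated as an expectation by F{\ae}rgeman \cite{FAE}. As far as we know, both the twisted case and the parabolic case of the question were open.

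We show that \emph{the answer is positive for every reductive group, every curve, every parabolic structure and every complex level} (theorem \ref{thm:main}). In particular the parabolic quantum Hitchin systems are regular. The proof uses no Hecke operators.

One step of the method, the reduction to lines, follows Laurent's paper \cite{LAU}. He shows that regularity passes from the leaves of a conic lagrangian foliation to the module itself. For this he straightens the foliation by a contact transformation, cuts down to dimension one by non characteristic restrictions, and compares solutions of finite and of infinite order. Here, on a family of non characteristic lines, we measure the growth of the infinite order operators which make the module regular. We then pass from the general lines of the family to the special ones.

What results is a statement about irregular modules. Each component of the characteristic variety has an order of irregularity $s\in[0,1)$. If $s>0$, its smooth part carries a function $h_s$, homogeneous of degree $s$, which is the size of the leading exponents. We prove that \emph{for the largest order $s$, the function $h_s$ is bounded near the singular points} (theorem \ref{thm:max}). So the module must be regular if the multiples $c\gl$ of its characteristic covectors have suitable limits when $c\to\infty$. On the nilpotent cone such limits exist, because $\Bun_G$ is a stack.

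The order and the function $h_s$ are an elementary form of the slopes and microcharacteristic varieties of \cite{ENS}. The upper estimate in our proof is in essence contained in the Gevrey theory of Aoki \cite{AOKI} and Honda \cite{HONDA}; we prove directly what we need. The new point is the bound on the exponents which is obtained by combining it with a lower estimate. The canonical parabolic reduction of a nilpotent Higgs field is used in \cite{BD}, and the contraction by the associated cocharacter is classical (see \cite{TAY} for a recent use).

Section 1 fixes the definitions and the classical theorems that we need. Section 2 introduces the order and the size of the irregularity. Section 3 contains the estimates, from which the maximum principle is deduced in section 4. In section 5 we apply it to group actions and to parabolic bundles. Section 6 shows on an example that the restriction to the largest order cannot be removed.

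\section{Regularity}

Let $X$ be a complex manifold of dimension $n$, let $\pi:T^*X\to X$ be its cotangent bundle and $\dot T^*X$ the complement of the zero section. Conic means invariant under $\C^*$, and sheaves on conic open subsets of $\dot T^*X$ are viewed on the projective cotangent bundle. We write $\cE$ for the sheaf of microdifferential operators, $\cE(k)$ for those of order at most $k$, $\sigma_k$ for the symbol, and $\cE^\infty$ for the operators of infinite order \cite{SKK}.

Let $\cM$ be a holonomic $\cE$-module with support $\gL$, and let $\gL^\circ$ be the smooth part of $\gL$. A \textsl{lattice} is a coherent $\cE(0)$-submodule which generates $\cM$. We put $\cM^\infty=\cE^\infty\otimes_\cE\cM$ and
$$\cJ=\{\,P\in\cE(1)\mid \sigma_1(P)|_\gL=0\,\}.$$

\begin{defin}[{\cite[Def.~1.1.16]{KK}}]\label{def:reg}
The module $\cM$ is \textsl{regular} if it has a lattice stable under $\cJ$ near each point of a dense open subset of $\gL^\circ$. A holonomic $\cD_X$-module is regular if the associated $\cE$-module is regular on $\dot T^*X$.
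\end{defin}

Our main tool is the following theorem of Kashiwara and Kawai.

\begin{thm}[{\cite[Th.~5.2.1]{KK}}]\label{thm:KK}
For every holonomic $\cE$-module $\cM$ there is a regular holonomic $\cE$-module $\cN$, with the same support, such that $\cM^\infty\simeq\cN^\infty$.
\end{thm}

We use two other results of \cite{KK}. Inverse images of regular holonomic $\cD$-modules are regular (Cor.~5.4.8). Near any $\gl\in\gL$, a contact transformation puts $\gL$ in \textsl{generic position}, which means that $\gL$ meets the fiber of $\pi$ through $\gl$ only along $\C^*\gl$ (Cor.~1.6.4).

On a smooth algebraic variety, regularity includes a condition at infinity. A holonomic algebraic $\cD$-module is regular if and only if its inverse image on every smooth curve has regular singularities at all points of the completed curve \cite[Th.~6.1.6]{HTT}.

Let $\cX$ be a smooth algebraic stack, locally of finite type over $\C$. Let $\cT\to\cX$ be a torsor under a torus $H$, and let $\kappa\in\mathrm{Lie}(H)^*$. A \textsl{chart} is a smooth morphism $S\to\cX$ from a smooth variety, with a trivialization of $\cT$ on $S$.

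\begin{defin}
A coherent \textsl{$\kappa$-twisted $\cD$-module} $\cM$ on $\cX$ is a system of coherent algebraic $\cD_S$-modules $\cM_S$, indexed by the charts and compatible with smooth inverse images. A change of trivialization $g:S\to H$ acts by tensor product with the connection $g^\kappa=(\cO_S,d+\kappa(g^{-1}dg))$. The module is \textsl{regular holonomic} if every $\cM_S$ is so in the algebraic sense.
\end{defin}

This is the twisting by an arbitrary complex combination of line bundles. The characteristic varieties $\gL_S$ of the $\cM_S$ are the inverse images in $S\times_\cX T^*\cX\subset T^*S$ of a closed conic substack $\gL\subset T^*\cX$, the characteristic variety of $\cM$.

Finally we recall the finiteness theorem. Take coordinates $(x,t)$ on $X\subset Y\times\C$, with $x=(x_1,\dots,x_{n-1})$, dual coordinates $(\xi,\tau)$ and derivations $D_i$, $D_t$. On $\{\tau\neq0\}$, let $\rho$ be the projection of the projective cotangent bundle to $Y$. The operators which commute with the $x_i$ and with $D_t$ form commutative sheaves of rings $\cA(0)\subset\cA\subset\cA^\infty$ on $Y$. We write $\tau$ for $D_t$. Then $\cA^\infty$ consists of the series $U=\sum_{j\in\Z}U_j(x)\tau^j$ whose sup norms on each compact set $W$ satisfy
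\begin{equation}\label{equ:growth}
\limsup_{j\to+\infty}\big(|U_{-j}|_W/j!\big)^{1/j}<\infty,\qquad \lim_{j\to+\infty}\big(j!\,|U_j|_W\big)^{1/j}=0 .
\end{equation}
The subsheaf $\cA(k)$ is given by $U_j=0$ for $j>k$, and $\cA=\bigcup\cA(k)$. The rings $\cA$ and $\cA(0)$ are coherent, and the stalks of $\cA(0)$ are local and noetherian.

\begin{thm}[{\cite[Ch.~II]{SKK}, \cite[\S\S3--4]{KV}}]\label{thm:fin}
If $\rho$ is finite on the support of $\cM$, then $\rho_*\cM$ is coherent over $\cA$, and the direct image of a lattice is coherent over $\cA(0)$.
\end{thm}

We put $\theta=\tau\,\partial/\partial\tau$, so that $[-tD_t,U]=\theta U$ for $U\in\cA^\infty$.

\section{Microlocal irregularity}

Let $\cM$ be a holonomic $\cE$-module. We work near a point of $\gL^\circ$. An \textsl{Euler operator} is an element $\vt$ of $\cJ$ such that $\sigma_k([\vt,P])=k\,\sigma_k(P)$ on $\gL$ for all $P\in\cE(k)$. If $\gL=\{t=0,\ \xi=0\}$, one may take $\vt=-tD_t$. The symbols of two Euler operators agree to second order on $\gL$, so their difference lies in $\cE(-1)\cJ^2+\cE(0)$.

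\begin{defin}
Let $s\in[0,1)$ be rational. An \textsl{$s$-filtration} of $\cM$ is an increasing family of lattices $(\cM_a)_{a\in q^{-1}\Z}$, where $q\geq1$ is an integer with $qs\in\Z$, such that
$$\cE(k)\cM_a=\cM_{a+k},\qquad \cJ\cM_a\subset\cM_{a+s}.$$
\end{defin}

By repeating the terms, we may replace $q$ by any multiple. An $s$-filtration is then an $s'$-filtration for every rational $s'\in[s,1)$.

Assume $s>0$ and put $\gr_a\cM=\cM_a/\cM_{a-1/q}$. Since $s<1$, the graded module $\gr\cM$ is killed by the ideal of $\gL$. The operator $\vt$ induces an endomorphism $\Theta$ of degree $s$ of $\gr\cM$. It is linear over the homogeneous functions on $\gL$ because $s>0$. It does not depend on $\vt$ because $\max(2s-1,0)<s$.

Thus $\Theta^q$ is an endomorphism of the coherent sheaf $\bigoplus_{0\le a<1}\gr_a\cM$, with coefficients homogeneous of degree $qs$. We evaluate it on the fiber at a covector $\gl\in\gL^\circ$ and define the \textsl{size}
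$$h_s(\gl)=\big(\text{spectral radius of }\Theta^q(\gl)\big)^{1/q}.$$
It does not change when $q$ is replaced by a multiple, and
\begin{equation}\label{equ:hom}
h_s(c\gl)=|c|^s\,h_s(\gl)\qquad(c\in\C^*).
\end{equation}

\begin{lem}\label{lem:indep}
The function $h_s$ does not depend on the $s$-filtration. Hence it is invariant under quantized contact transformations, and it vanishes wherever $\cM$ has an $s'$-filtration with $s'<s$.
\end{lem}

\begin{proof}
Let $(\cM_a)$ and $(\cM'_a)$ be two $s$-filtrations with the same $q$, and let $d=qs$. Apply the Cayley--Hamilton theorem to a minimal system of generators of $\gr\cM$ at $\gl$. We get a polynomial $\chi(z)=z^r+\sum a_iz^{r-i}$, with $a_i$ homogeneous of degree $id$, such that $\chi(\Theta^q)=0$ and the roots of $\chi$ at $\gl$ are the eigenvalues of $\Theta^q(\gl)$.

Lift $\chi(\Theta^q)$ to an operator $Q=\vt^{qr}+\sum A_i\vt^{q(r-i)}$. Then $Q\cM_a\subset\cM_{a+rd-1/q}$. There is an $N$ with $\cM_{a-N}\subset\cM'_a\subset\cM_{a+N}$ for all $a$, so
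$$Q^k\cM'_a\subset\cM'_{a+krd-k/q+2N}.$$
Hence $\chi(\Theta'^q)$ is nilpotent, and every eigenvalue of $\Theta'^q(\gl)$ is an eigenvalue of $\Theta^q(\gl)$. We conclude by symmetry. For the last assertion, note that $\Theta=0$ when an $s'$-filtration is viewed as an $s$-filtration.
\end{proof}

\begin{prop}\label{prop:order}
To each connected component $\gL'$ of $\gL^\circ$ is attached a rational number $s\in[0,1)$, its \textsl{order}, with the following properties.
\begin{enumerate}
\item The module $\cM$ has an $s$-filtration near every point of $\gL'$.
\item If $s>0$, then $h_s$ is continuous on $\gL'$ and its zero set is a nowhere dense analytic subset.
\end{enumerate}
The module $\cM$ is regular if and only if all the orders are $0$.
\end{prop}

\begin{proof}
By a quantized contact transformation we may assume that $\gL=\{t=0,\ \xi=0\}$ and work at $\gl=(0;dt)$, with $\vt=-tD_t$. Let $M$, $A$, $A(0)$ be the stalks of $\cM$, $\cA$, $\cA(0)$, and let $F$ be the field of fractions of $\cO_{Y,0}$. By theorem \ref{thm:fin}, $M$ is finite over $A$. It has no torsion: a torsion element generates an $\cE$-module whose support is a proper analytic subset of $\gL$, and such a module is zero by involutivity.

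The space $F((\tau^{-1}))\otimes_AM$ carries the commuting operators $\vt$ and $D_i$, which lift the derivations $\theta$ and $\partial_i=\partial/\partial x_i$. We apply the formal decomposition theorem \cite{LEV} to $\vt$. There are a finite extension $F'$ of $F$ and an integer $q$ such that
$$V=F'((\tau^{-1/q}))\otimes_AM=\bigoplus_\varphi V_\varphi ,\qquad \varphi\in\tau^{1/q}F'[\tau^{1/q}],$$
where $\vt-\theta\varphi$ is regular on $V_\varphi\neq0$. Enlarging $F'$, we have $V_\varphi=F'((\tau^{-1/q}))\otimes_{F'}W_\varphi$, where $W_\varphi$ is a finite sum of generalized eigenspaces of $\vt-\theta\varphi$ in $V_\varphi$.

For $\varphi\ne\psi$, the component $V_\varphi\to V_\psi$ of $D_i$ is linear and commutes with $\vt$, so it is zero. The operator $D_i-\partial_i\varphi$ commutes with $\vt-\theta\varphi$, so by the Leibniz rule it preserves each generalized eigenspace.

Let $s$ be the largest degree in $\tau$ of the $\varphi$, with $s=0$ if they all vanish. Put $V_a=\tau^a\bigoplus_\varphi F'[[\tau^{-1/q}]]\,W_\varphi$. Then $\vt$ and the $D_i$ map $V_a$ to $V_{a+s}$. If $s>0$, there is a $v\in V_0$ such that $\vt^kv\notin V_{ks-1/q}$ for all $k$. Since $M$ spans $V$, the Leibniz rule gives:
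\begin{equation}\label{equ:rate}
\text{if $s'\geq0$ and $\vt^ku\in V_{ks'+O(1)}$ for each $u\in M$, then $s\le s'$.}
\end{equation}

Let $L\subset M$ be the stalk of a lattice. It is finite over $A(0)$, so it lies in some $V_a$. Since $t$ vanishes on $\gL$, we have $t^NL\subset\cE(-1)L$ for some $N$, whence $\vt^{Nk}L\subset\cE((N-1)k)L$ for all $k$. By (\ref{equ:rate}), $s\le1-1/N<1$.

Put $M_a=M\cap V_a$. Choose an $A$-linear injection $M\to A^r$, where $r$ is the rank of $M$. It maps $M_a$ into some $A(k)^r$, so $M_a$ is finite over $A(0)$. Moreover $M_a$ is stable under $t=-\vt D_t^{-1}$ and under the $D_iD_t^{-1}$. For $u\in M$, the module $\cE(0)u$ is finite over $A(0)$. By Nakayama's lemma it is generated over $A(0)$ by the images of $u$ under the monomials in $t$ and the $D_iD_t^{-1}$. Hence $M_a$ is an $\cE(0)$-module. As $\cJ$ is generated over $\cE(0)$ by $1$, $\vt$ and the $D_i$, the $M_a$ define an $s$-filtration near $\gl$.

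Assume $s>0$. The endomorphism $\Theta$ of $\gr M$ is not nilpotent. Otherwise $\vt^NM_a\subset M_{a+Ns-1/q}$ for some $N$, against (\ref{equ:rate}). The module $\gr M\subset\gr V$ has no $\cO_{Y,0}$-torsion. Let $\chi$ be the characteristic polynomial of $\tau^{-qs}\Theta^q$ on $F\otimes\bigoplus_{0\le a<1}\gr_aM$. Its coefficients are integral over $\cO_{Y,0}$, hence holomorphic. It annihilates $\tau^{-qs}\Theta^q$, and it is not a power of the variable.

So the eigenvalues at $x$ are among the roots of $\chi(x,\cdot)$, with equality where $\gr\cM$ is locally free. The pairs formed by a point and an eigenvalue make up the support of a coherent sheaf on $Y\times\C$, which is closed. Hence equality holds everywhere, and this proves property 2 near $\gl$.

By lemma \ref{lem:indep} and property 2, no point near $\gl$ admits an $s'$-filtration with $s'<s$. So $s$ is locally constant on $\gL^\circ$. The last assertion follows from definition \ref{def:reg}.
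\end{proof}

We may thus speak of the order of an irreducible component of $\gL$. If all the orders are at most $s$, then $h_s$ is a continuous function on $\gL^\circ$, equal to $0$ on the components of smaller order. For a $\cD$-module, $\gL^\circ$ denotes the smooth part of the characteristic variety outside the zero section, and we give the order $0$ to the zero section.

\begin{lem}\label{lem:smooth}
The order and the size of a holonomic $\cD$-module are unchanged by smooth inverse image and by tensor product with a flat line bundle.
\end{lem}

\begin{proof}
A flat line bundle is locally trivial, so only the first case needs a proof. Let $X'=X\times\C^d$, with coordinates $y$ on $\C^d$. Let $\gl'$ be the point above $\gl\in\gL^\circ$ where $y=0$. The germs at $\gl'$ of the microlocalized inverse image $\cM'$ are sums of terms $P\otimes u$, where $u\in\cM_\gl$ and the symbol of $P$ does not depend on the variables dual to $y$.

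Given an $s$-filtration of $\cM$, let $\cM'_a=\cE_{X'}(0)(1\otimes\cM_a)$. The bimodule $\cJ'$ is generated on the left by $\cJ$ and the $D_{y_i}$. So $(\cM'_a)$ is an $s$-filtration, and $\vt$ is still an Euler operator.

The map $u\mapsto1\otimes u$ induces a surjection from the fiber of $\gr\cM$ at $\gl$ to the fiber of $\gr\cM'$ at $\gl'$, commuting with $\Theta^q$. The map $P\otimes u\mapsto(P|_{y=0})u$ induces a left inverse. So $h_s(\gl')=h_s(\gl)$, and the orders agree by proposition \ref{prop:order}.
\end{proof}

\section{A growth problem for $\cE$-modules}

We first express the infinite order sections of a module as series in the single variable $\tau$, with $x$ as a parameter.

\begin{lem}\label{lem:inf}
If $\rho$ is finite on the support of $\cM$, the natural map $\cA^\infty\otimes_\cA\rho_*\cM\to\rho_*\cM^\infty$ is an isomorphism.
\end{lem}

\begin{proof}
This is the usual consequence of the division theorem. It is enough to treat the stalk $M$ at a point of the support. After adding to $t$ an affine function of $x$, we may assume that $t=0$ and $\xi=0$ at this point.

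For $k<n$, let $B_k$ be the ring of germs whose total symbol depends only on $x,\tau,\xi_1,\dots,\xi_k$, and let $B_n$ be the stalk of $\cE$. Put $z_k=D_kD_t^{-1}$ for $1\le k<n$, and $z_n=t$. Suppose that $P\in B_k(0)$ and that $\sigma_0(P)$ vanishes to finite order $N$ on the $z_k$-axis. The division theorem \cite[Ch.~II, \S2.2]{SKK} says that $B_k/B_kP$ is free over $B_{k-1}$ with basis $1,z_k,\dots,z_k^{N-1}$. The same holds for the rings of operators of order at most $0$, and for those of infinite order.

(The division is usually stated in the whole ring and for a variable $\xi_k$. By uniqueness, the quotient and the remainder commute with $D_t,x_{k+1},\dots,x_{n-1}$ when the data do. To divide with respect to $t$, add a variable $y$, work at $dt+dy$, and make $(D_t-D_y)D_y^{-1}$ a coordinate function by a quantized contact transformation. Uniqueness shows that the quotient and the remainder commute with $D_y$, and then with $y$.)

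Therefore $B^\infty_{k-1}\otimes_{B_{k-1}}F\to B_k^\infty\otimes_{B_k}F$ is bijective when $F$ is a direct sum of modules $B_k/B_kP$. Every element of such an $F$, or of $M$, lies in a $B_k(0)$-submodule which is finite over the noetherian ring $B_{k-1}(0)$. So it is killed by a monic polynomial in $z_k$ with coefficients in $B_{k-1}(0)$, which is an admissible $P$. Hence $M$ is the cokernel of a map between two such sums, and the bijectivity holds for $F=M$. We compose these bijections for $k=1,\dots,n$.
\end{proof}

In the rest of this section $s\in(0,1)$ is fixed and $qs\in\Z$. For a series $U\in\cA^\infty$, or a matrix of such series, defined near a compact set $W$, we put
$$\nu_W(U)=\limsup_{j\to+\infty}\big(j!^{1/s}\,|U_j|_W\big)^{1/j}\in[0,+\infty].$$
We write $\nu_x$ when $W=\{x\}$. Clearly $\nu_W(U+V)\le\max(\nu_W(U),\nu_W(V))$.

\begin{lem}\label{lem:nu}
If $a\in\cA$, then $\nu_W(aU)\le\nu_W(U)$. If $U,V\in\cA^\infty$, then $\nu_W(UV)\le2^{1/s}\max(\nu_W(U),\nu_W(V))$.
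\end{lem}

\begin{proof}
Let $|U_j|\le c_1K^jj!^{-1/s}$ for $j\geq0$, and $|a_{-k}|\le c_1L^kk!$ for $k\ge0$. For $j\geq0$,
$$\sum_{k\ge0}|a_{-k}U_{j+k}|\le c_1^2K^jj!^{-1/s}\sum_{k\geq0}(LK)^kk!^{1-1/s},$$
and the last series converges since $s<1$. The finitely many positive powers of $\tau$ in $a$ only contribute a polynomial factor in $j$. This proves the first inequality. It reduces the second one to series without negative powers, for which we use $j!\,(m-j)!\ge2^{-m}m!$.
\end{proof}

The next two propositions bound the growth of a solution from above and from below.

\begin{prop}\label{prop:upper}
Let $a_1,\dots,a_r\in q^{-1}\Z$. Let $U^1,\dots,U^r\in\cA^\infty$ satisfy, near $W$, a system
$$\theta U^\alpha=\sum_\beta c^{\alpha\beta}U^\beta,$$
where $c^{\alpha\beta}\in\cA$ has order at most $s+a_\alpha-a_\beta$. Then $\nu_W(U^\alpha)<\infty$ for all $\alpha$.
\end{prop}

\begin{proof}
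Here $b,k,k'$ run through $q^{-1}\Z$, with $k,k'\ge0$. We write $k!=\Gamma(k+1)$, so that $k!\,k'!\le(k+k')!$. Let $u(b)$ be the largest of the norms $|U^\alpha_j|_W$ with $j-a_\alpha=b$, or $0$ if there is none.

The coefficient of $\tau^{s+a_\alpha-a_\beta-k}$ in $c^{\alpha\beta}$ is bounded by $c_1L^kk!$ for some $c_1$ and $L$. Comparing the coefficients of $\tau^j$ in the system, we find $b_0\geq1$ and $c_2$ such that
\begin{equation}\label{equ:rec}
b\,u(b)\le c_2\sum_{k'}L^{k'}k'!\,u(b-s+k')\qquad(b\ge b_0).
\end{equation}
Put $v(b)=\sup_k\,(2L)^kk!\,u(b+k)$. This is finite by the second condition of (\ref{equ:growth}). We apply (\ref{equ:rec}) at $b+k$:
$$(2L)^kk!\,u(b+k)\le\frac{c_2}b\sum_{k'}2^{-k'}(2L)^{k+k'}(k+k')!\,u(b-s+k+k')\le\frac{c_3}b\,v(b-s).$$
So $v(b)\le c_3\,v(b-s)/b$ for $b\geq b_0$. By iteration $u(b)\le v(b)\le c_4^{\,b}/(b/s)!$, and Stirling's formula gives the result.
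\end{proof}

\begin{prop}\label{prop:lower}
Let $U$ be an invertible matrix over $\cA^\infty$ and $\Psi$ a matrix over $\cA(0)$, both defined near $x$. Put
$$U^{(0)}=U,\qquad U^{(k+1)}=\theta U^{(k)}+U^{(k)}\Psi,\qquad\Phi^{(k)}=U^{(k)}U^{-1}.$$
If $\nu_x(U)<K$ and $\nu_x(U^{-1})<K$, the coefficient of $\tau^{ks}$ in $\Phi^{(k)}$ satisfies
$$\limsup_{k\to\infty,\ q|k}\big|\Phi^{(k)}_{ks}(x)\big|^{1/k}\le\frac2s\,(\ee K)^s .$$
\end{prop}

\begin{proof}
We evaluate all the series at $x$, and put $V=U^{-1}$. Define $\Psi^{(0)}=1$ and $\Psi^{(i+1)}=\theta\Psi^{(i)}+\Psi^{(i)}\Psi$. Then
$$U^{(k)}=\sum_i\binom ki(\theta^{k-i}U)\,\Psi^{(i)}.$$
Choose $R$ and $L$ with $|\Psi_{-m}|\le(R/2)(L/2)^mm!$ for all $m\geq0$. Induction on $i$ gives $|\Psi^{(i)}_{-m}|\le(m+R)^iL^mm!$. Hence
$$|\Phi^{(k)}_p|\le\sum_{j-m+j'=p}(|j|+m+R)^k\,|U_j|\,L^mm!\,|V_{j'}|\le k!\,\ee^R\,w_p,$$
where we used $z^k\le k!\,\ee^z$, and where $w_p$ is the coefficient of $\tau^p$ in
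$$w=\Big(\sum_j\ee^{|j|}|U_j|\tau^j\Big)\Big(\sum_{m\ge0}(\ee L)^mm!\,\tau^{-m}\Big)\Big(\sum_j|V_j|\tau^j\Big).$$
By lemma \ref{lem:nu}, $\nu(w)<2^{1/s}\ee K$. So
$$|\Phi^{(k)}_{ks}|\le c_1\,k!\,(2^{1/s}\ee K)^{ks}\,(ks)!^{-1/s}.$$
Finally $\big(k!\,(ks)!^{-1/s}\big)^{1/k}$ tends to $1/s$.
\end{proof}

\section{A microlocal maximum principle}

\begin{thm}\label{thm:max}
Let $\cM$ be a holonomic $\cE$-module on a conic open subset of $\dot T^*X$, with support $\gL$. Let $s\in(0,1)$ be rational, and assume that all the components of $\gL$ have order at most $s$. Then $h_s$ is bounded in a neighborhood of each point of $\gL$.
\end{thm}

\begin{proof}
If $n=1$, then $\gL$ is smooth and $h_s$ is continuous. Let $n>1$. By lemma \ref{lem:indep} we may assume that $\gL$ is in generic position at the given point $\gl_0=(0;dt)$.

The canonical $1$-form vanishes on $\gL$ and equals $\tau\,dt$ on $\{x=0\}$. So $t$ is constant on the components of $\gL\cap\{x=0\}$, and near $\gl_0$ this set is $\C^*\gl_0$. After shrinking, $\rho$ is therefore finite on the support, and $\C^*\gl_0$ is the only point above $0$. In particular the lines $\{x\}\times\C$ are non characteristic.

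Let $\cN$ be the regular module of theorem \ref{thm:KK}. Choose maximal $\cA$-free families $\bm$ in $(\rho_*\cM)_0$ and $\bn$ in $(\rho_*\cN)_0$, written as columns. By theorem \ref{thm:fin} they stay free on a neighborhood $Y_0$ of $0$. Shrinking $Y_0$, we find $a\in\cA(0)$ with $\sigma_0(a)\not\equiv0$ such that $a\,\rho_*\cM$ lies in the span of $\bm$ and $a\,\rho_*\cN$ in the span of $\bn$. By lemma \ref{lem:inf}, after shrinking again, there are matrices $U$ and $V$ over $\cA^\infty(Y_0)$ with
$$a\,\bm=U\bn,\qquad a\,\bn=V\bm .$$
Their coefficients $U_j(x)$ and $V_j(x)$ are holomorphic on the whole of $Y_0$.

Call a point $x\in Y_0$ \textsl{good} if the following conditions hold:
\begin{itemize}
\item $\sigma_0(a)(x)\neq0$;
\item above a neighborhood of $x$, the support is a disjoint union of smooth sheets, each mapped isomorphically by $\rho$;
\item on each sheet $\cM$ has an $s$-filtration, and $\cN$ has a lattice stable under $\cJ$, whose graded modules are locally free over $\cO_Y$.
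\end{itemize}
By proposition \ref{prop:order}, the set $Z$ of the other points is closed and is contained in a countable union of locally closed analytic hypersurfaces.

We claim that a good point $x$ has a compact neighborhood $W$ such that
\begin{equation}\label{equ:up}
\nu_W(U)<\infty,\qquad\nu_W(V)<\infty,
\end{equation}
and that every $\gl\in\gL$ above $x$ with $\tau=1$ satisfies
\begin{equation}\label{equ:low}
h_s(\gl)\le\frac2s\,\ee^s\max\big(\nu_x(U),\nu_x(V)\big)^s .
\end{equation}

Each sheet is lagrangian, so it is the conormal to a graph $t=f(x)$. On this sheet we take $\vt=-(t-f(x))D_t$. This defines an operator $\vt$ on $\rho_*\cM^\infty=\rho_*\cN^\infty$, with $[\vt,b]=\theta b$ for $b\in\cA^\infty$.

On each sheet, lift bases of the $\gr_c\cM$, $0\le c<1$, to sections $m'_i\in\cM_{a_i}$, where $0\le a_i<1$. By Nakayama's lemma, and since $D_t^{-1}$ acts injectively, we have $\cM_c=\bigoplus_i\cA(\lfloor c-a_i\rfloor)m'_i$ for all $c$. Collecting the sheets, we obtain an $\cA$-basis $\bm'$ of $\rho_*\cM$. In the same way we obtain a basis $\bn'$ of $\rho_*\cN$. Then
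$$\vt\bm'=\Phi\bm',\qquad\vt\bn'=\Psi\bn',$$
where the entry $\Phi_{il}$ has order at most $s+a_i-a_l$, and $\Psi$ has order at most $0$.

By lemma \ref{lem:inf}, $\bm'=U'\bn'$ for an invertible matrix $U'$ over $\cA^\infty$. Let $V'$ be its inverse. Applying $\vt$, we get
$$\theta U'=\Phi U'-U'\Psi,\qquad\theta V'=\Psi V'-V'\Phi .$$
Give the weight $a_i$ to the row $i$ of $U'$, and the weight $-a_l$ to the column $l$ of $V'$. Proposition \ref{prop:upper} then shows that $\nu_W(U')$ and $\nu_W(V')$ are finite for $W$ small.

Near $x$ the element $a$ is invertible, and $\bm$, $\bn$ are bases. So $U$ and $V$ are obtained from $U'$ and $V'$ by multiplication on both sides by invertible matrices over $\cA$. By lemma \ref{lem:nu} this changes neither $\nu_W$ nor $\nu_x$. This proves (\ref{equ:up}).

Next, $\vt^k\bm'=\Phi^{(k)}\bm'$, where $\Phi^{(k)}$ is the matrix which proposition \ref{prop:lower} attaches to $U'$ and $\Psi$. Let $k$ be a multiple of $q$. The matrix of $\Theta^k$ at the points above $x$ with $\tau=1$ is obtained from $\Phi^{(k)}_{ks}(x)$ by replacing with $0$ the entries for which $a_i\ne a_l$. The formula for the spectral radius and proposition \ref{prop:lower} give (\ref{equ:low}).

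It remains to pass from the good lines to the others. Let $S^1$ be the unit circle of $\C$. The set $S^1Z$ has Lebesgue measure zero in $\C^{n-1}$, so there are points $y$ arbitrarily close to $0$ with $S^1y\cap Z=\emptyset$. For such a $y$ and a small closed ball $B$ centered at $0$, the compact set $W=B+S^1y$ consists of good points, and the discs $\{x+\zeta y\mid|\zeta|\le1\}$, $x\in B$, lie in $Y_0$.

By (\ref{equ:up}) and compactness, $K=\max(\nu_W(U),\nu_W(V))$ is finite. The maximum principle on the discs gives $|U_j|_B\le|U_j|_W$ and $|V_j|_B\le|V_j|_W$ for all $j$. Hence $\nu_x(U)\le K$ and $\nu_x(V)\le K$ for $x\in B$. By (\ref{equ:low}) and (\ref{equ:hom}),
$$h_s\le\frac2s\,(\ee K)^s\,|\tau|^s$$
above $B\setminus Z$. These points are dense in the part of $\gL^\circ$ lying above the interior of $B$, and $h_s$ is continuous on $\gL^\circ$.
\end{proof}

\begin{cor}\label{cor:max}
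Let $\cM$ be a holonomic $\cD_X$-module and $\gl$ a point of its characteristic variety, possibly on the zero section. Assume that the components through $\gl$ have order at most $s$, with $0<s<1$. Then $h_s$ is bounded near $\gl$. If $\gl$ is on the zero section, then $h_s$ tends to $0$ at $\gl$.
\end{cor}

\begin{proof}
Off the zero section this is the theorem. If $\gl$ is on the zero section, every component which meets the fiber of $\gl$ passes through $\gl$. The unit sphere of this fiber is compact, so $h_s$ is bounded on the unit covectors above a neighborhood of $\pi(\gl)$. We conclude by (\ref{equ:hom}).
\end{proof}

\section{Applications and examples}

The simplest application is to group actions.

\begin{cor}\label{cor:group}
Let an algebraic group $K$ act on a smooth variety $X$. Let $\cM$ be a holonomic algebraic $\cD_X$-module such that $k^*\cM\simeq\cM$ for all $k\in K$. Assume that the closure of each $K$-orbit in the characteristic variety meets the zero section. Then the analytic module associated to $\cM$ is regular.
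\end{cor}

\begin{proof}
There are finitely many components; let $s$ be the largest order. If $s>0$, the function $h_s$ is constant on the orbits and tends to $0$ at the zero section. So it vanishes identically, which contradicts proposition \ref{prop:order}.
\end{proof}

\begin{ex}
Let $\mathfrak k\oplus\fp$ be a symmetric pair, and consider the holonomic system of invariant eigendistributions on $\fp$. Its characteristic variety consists of commuting pairs $(x,\xi)$ with $\xi$ nilpotent. The cocharacter of a normal $\mathfrak{sl}_2$-triple of $\xi$ drives such a pair to the zero section. We recover in this way the regularity on the manifold $\fp$, which is a theorem of Laurent \cite{SYM}.
\end{ex}

Now let $\cM$ be a holonomic twisted module on a stack $\cX$, with characteristic variety $\gL$. Two points of charts whose images in $T^*\cX$ are isomorphic come from one point of a third chart. By lemma \ref{lem:smooth}, the property of lying in $\gL^\circ$, the order and the size depend only on the isomorphism class of a point of $\gL$. The components of positive order therefore define a closed conic substack $\Irr(\cM)\subset\gL$.

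\begin{lem}\label{lem:escape}
Let $S$ be a chart and $\gl\in\gL_S$. Let $s$ be the largest order of the components through $\gl$, and assume $s>0$. Then $\gl$ has a neighborhood $\cU$ in $\gL_S$, for the classical topology, with the following property. If $\mu\in\gL_S^\circ$ has order $s$ and $h_s(\mu)>0$, then for $|c|$ large no point of $\cU$ is isomorphic to $c\mu$ in $T^*\cX$.
\end{lem}

\begin{proof}
By corollary \ref{cor:max}, we may choose $\cU$ so that $h_s$ is bounded on $\cU\cap\gL_S^\circ$. A point isomorphic to $c\mu$ lies in $\gL_S^\circ$ and has size $|c|^sh_s(\mu)$.
\end{proof}

We come to parabolic bundles. Let $C$ be a smooth connected projective curve and $G$ a connected reductive group. We fix an invariant non degenerate form on its Lie algebra $\fg$. Let $z_1,\dots,z_m$ be distinct points of $C$, with $m\ge0$, and let $Q_1,\dots,Q_m$ be parabolic subgroups of $G$. Let $\cB$ be the smooth stack of $G$-bundles $E$ on $C$ equipped with points $y_i\in E_{z_i}/Q_i$.

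Put $\cL=K_C(z_1+\dots+z_m)$. A point of $T^*\cB$ is a triple $\gl=(E,y,\phi)$, where $\phi\in H^0(C,\fg_E\otimes\cL)$ has its residue at $z_i$ in the nilradical of the parabolic subalgebra defined by $y_i$. The \textsl{global nilpotent cone} $\Nilp$ is the closed substack where $\phi$ is everywhere nilpotent.

We fix any torus torsor $\cT\to\cB$ and any $\kappa$. This allows all the complex powers of the determinant line bundles and of the line bundles attached to the marked points.

\begin{thm}\label{thm:main}
A coherent $\kappa$-twisted $\cD$-module on $\cB$ whose characteristic variety is contained in $\Nilp$ is regular holonomic.
\end{thm}

As $\cB$ is not quasi-compact, there may be no component of largest order. We get round this by a discrete invariant, which we now define.

For each nilpotent orbit $O\subset\fg$, fix $e\in O$ and an $\mathfrak{sl}_2$-triple containing $e$. Let $\gamma$ be its cocharacter, $\fg=\bigoplus\fg_j$ the associated grading, with $e\in\fg_2$, and $P$ the parabolic subgroup with Lie algebra $\fp=\fg_{\ge0}$. Recall that $P$ contains the centralizer of $e$, and that $(\ad e)^j:\fg_{-j}\to\fg_j$ is bijective \cite[Ch.~3]{CM}. We get an equivariant morphism $O\to G/P$, which is invariant under homotheties.

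Let $\gl=(E,y,\phi)\in\Nilp$, and let $O$ be the orbit of $\phi$ at the general point of $C$. The morphism $O\to G/P$ defines a reduction of $E$ to $P$ on an open set. Since $G/P$ is proper, this extends to a reduction $E_P$ on $C$, and $\phi$ is a section of $(\fg_{\ge2})_{E_P}\otimes\cL$. Each $y_i$ now determines a $P$-orbit $O_i\subset G/Q_i$. We define the \textsl{height} of $\gl$ by
$$\hgt(\gl)=\Big(-\dim O,\ \delta(\gl),\ -\sum_i\dim O_i\Big),\qquad\delta(\gl)=\deg\,(\fg_{>0})_{E_P},$$
and we order the heights lexicographically.

\begin{lem}\label{lem:well}
The set of heights is well ordered.
\end{lem}

\begin{proof}
The first and last entries take finitely many values, so it is enough to bound $\delta$ from below. Let $\mathcal G_j=(\fg_{\ge j}/\fg_{>j})_{E_P}$. For $j>0$, the map $(\ad\phi)^j:\mathcal G_{-j}\to\mathcal G_j\otimes\cL^j$ is generically bijective, and $\mathcal G_{-j}$ is dual to $\mathcal G_j$. Hence $2\deg\mathcal G_j\ge-j\dim\fg_j\deg\cL$. Finally $\delta=\sum_{j>0}\deg\mathcal G_j$.
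\end{proof}

Say that a family $(\gl_t)_{t\in T}$ of points of $\Nilp$ is \textsl{uniform} if the orbit $O$ is constant, the reductions $E_P$ fit into a reduction on $C\times T$, and the orbits $O_i$ are constant.

\begin{lem}\label{lem:semi}
Let $(\gl_t)$ be a family of points of $\Nilp$, parametrized by a smooth connected algebraic curve $T$, and let $0\in T$. After replacing $T$ by a Zariski neighborhood of $0$, either the family is uniform, or $\hgt(\gl_t)<\hgt(\gl_0)$ for all $t\ne0$.
\end{lem}

\begin{proof}
Let $O$ be the orbit of $\phi$ at the general point of $C\times T$, and let $\Omega\subset C\times T$ be the open set where $\phi$ lies in $O$. We may assume that $\Omega$ meets $C\times\{t\}$ for all $t\ne0$. If it does not meet $C\times\{0\}$, the orbit of $\gl_0$ has smaller dimension and we are in the second case.

Otherwise we have a section of $E/P\to C\times T$ over $\Omega$, which generically induces the reduction of each $\gl_t$. As a rational map on a smooth surface, it has finitely many points of indeterminacy. We may assume that they lie over $0$, and we resolve them by blowing up.

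The line bundle $\det(\fg/\fp)$ on $E/P$ is ample on the fibers of $E/P\to C\times T$. Its inverse image has the same degree on all the fibers of the blown up surface over $T$. For $t\neq0$ this degree is $-\delta(\gl_t)$. For $t=0$ it is $-\delta(\gl_0)$ plus the contributions of the exceptional curves. These are non negative, and they are positive for the curves which are not contracted in $E/P$. So either $\delta(\gl_t)<\delta(\gl_0)$ for $t\ne0$, or the section is defined everywhere and $\delta$ is constant.

In the latter case we may assume that the orbits $O_i$ are constant for $t\ne0$, and the orbits at $t=0$ lie in their closures. Either they are all the same, and the family is uniform, or one of them has smaller dimension.
\end{proof}

\begin{lem}\label{lem:contract}
Every $\gl\in\Nilp$ determines a point $\gr\gl\in\Nilp$ of the same height, with $\gr\gr\gl\simeq\gr\gl$, such that the following holds. For each uniform family $(\gl_t)$ over a smooth variety $T$, there is a family $(\gl_{c,t})$ over $\C\times T$ with
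$$\gl_{c,t}\simeq c^{-2}\gl_t\quad(c\ne0),\qquad\gl_{0,t}=\gr\gl_t .$$
\end{lem}

\begin{proof}
Consider for $c\neq0$ the maps
$$g\mapsto\gamma(c)g\gamma(c)^{-1}\ \text{ on }P,\qquad v\mapsto c^{-2}\Ad\gamma(c)\,v\ \text{ on }\fg_{\ge2},\qquad y\mapsto\gamma(c)y\ \text{ on }O_i .$$
They extend to morphisms defined for all $c\in\C$. For $c=0$ the first is the projection onto the Levi subgroup, and the second is the projection onto $\fg_2$. For the third, the Bruhat decomposition shows that $O_i$ contains a point fixed by $\gamma$; so $O_i$ is the quotient of $P$ by a subgroup normalized by $\gamma$, and the map is induced by the first one.

The last two maps are equivariant with respect to the first. We extend the structure group of $E_P$ along the first map, and we transport $\phi$ and the $y_i$ by the other two. This defines $\gl_{c,t}$. For $c\ne0$, the element $\gamma(c)$ gives an isomorphism with $c^{-2}\gl_t$. The condition on the residues is closed, so it persists at $c=0$.

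We define $\gr\gl$ by the same construction at $c=0$. At the general point of $C$ the field $\phi$ lies in $Pe$, so its component in $\fg_2$ is conjugate to $e$ under the Levi subgroup. Hence $\gr\gl$ has the orbit $O$, and its canonical reduction is the $P$-bundle just constructed. The bundles $\mathcal G_j$ and the orbits $O_i$ have not changed, so the height is the same. The three maps are idempotent at $c=0$, whence $\gr\gr\gl\simeq\gr\gl$.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:main}]
The module $\cM$ is holonomic because $\Nilp$ is isotropic. This is known \cite{GIN,BKV}, and we recall Ginzburg's argument. Let $\mathcal Y$ be the smooth stack of $P$-bundles with points $y_i$ in prescribed orbits $O_i$, and let $f:\mathcal Y\to\cB$ be the natural map. The tangent space of $\mathcal Y$ is the $H^1$ of a subsheaf of $\fp_{E_P}$, and $\fg_{\geq2}$ is orthogonal to $\fp$. So each $\gl\in\Nilp$ vanishes on the image of $df$ at the point given by its reduction. The covectors which vanish on the image of the differential of a morphism form an isotropic set. Thus, in a chart, $\Nilp$ is covered by countably many isotropic constructible sets, and it is isotropic.

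We now show that $\Irr(\cM)$ is empty. If not, by lemma \ref{lem:well} it has a point $\gl$ of minimal height. Since $\Irr(\cM)$ is closed and conic, it contains $\gr\gl$, by lemma \ref{lem:contract} with $T$ a point. Replacing $\gl$ by $\gr\gl$, we may assume that $\gr\gl\simeq\gl$.

Lift $\gl$ to a chart $S$. Let $s>0$ be the largest order of the components of $\gL_S$ through $\gl$, and let $\gL_1$ be such a component of order $s$. By proposition \ref{prop:order}, $\gL_1\cap\gL_S^\circ$ has a point where $h_s>0$. Choose a smooth connected algebraic curve $T$ and a morphism $t\mapsto\gl_t$ from $T$ to $\gL_1$, whose image contains this point and such that $\gl_0=\gl$. By the same proposition,
\begin{equation}\label{equ:generic}
\gl_t\in\gL_S^\circ\quad\text{and}\quad h_s(\gl_t)>0
\end{equation}
for all $t$ outside a countable set.

All the $\gl_t$ lie in $\Irr(\cM)$, so $\hgt(\gl_t)\ge\hgt(\gl)$. By lemma \ref{lem:semi}, the family is uniform near $0$. Lemma \ref{lem:contract} gives a family $(\gl_{c,t})$ with $\gl_{0,0}\simeq\gl$. It lies in $\gL$, which is closed and conic.

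The morphism $S\times_\cB T^*\cB\to T^*\cB$ is smooth. So near $(0,0)$ this family lifts to a holomorphic map with values in $\gL_S$, sending $(0,0)$ to $\gl$. For $(c,t)$ close to $(0,0)$, the lift lies in the neighborhood $\cU$ of lemma \ref{lem:escape}. Fix $t$ close to $0$ satisfying (\ref{equ:generic}). Then $c^{-2}\gl_t$ is isomorphic to a point of $\cU$ for all small $c\neq0$, which contradicts lemma \ref{lem:escape}. Hence $\Irr(\cM)=\emptyset$, and all the $\cM_S$ are regular as analytic modules.

It remains to check regularity at infinity. Let $\Gamma^\circ\to S$ be a morphism from a smooth curve, and let $w$ be a point of the completion $\Gamma$ of $\Gamma^\circ$. Regularity at $w$ may be tested on a ramified covering of $\Gamma$.

After such a covering, the morphism $\Gamma^\circ\to\cB$ extends to $w$. Indeed, by Steinberg's theorem, after a finite extension of $\C(\Gamma)$ the $G$-bundle is trivial on a dense open subset of $C_{\C(\Gamma)}$. It then comes from a point of a Beilinson--Drinfeld Grassmannian, which is ind-proper \cite{BD}. So the bundle extends, and the $y_i$ extend because the $G/Q_i$ are proper.

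On an \'etale neighborhood of $w$, the extended morphism factors through a chart $S'$. The inverse image of $\cM_{S'}$ is regular at $w$, since $\cM_{S'}$ is analytically regular. On the punctured neighborhood it differs from the inverse image of $\cM_S$ by a factor $g^\kappa$, where $g$ is a rational map to $H$. This factor has a logarithmic pole. So the inverse image of $\cM_S$ is regular at $w$, and the curve criterion ends the proof.
\end{proof}

\begin{rem}
The theorem extends to a non coherent module $\cM$ which, on each chart, is a union of coherent submodules with nilpotent characteristic variety. Let $j$ be the inclusion of a quasi-compact open substack. Then $j^*\cM$ is the union of its coherent submodules $\cM'$ \cite[\S7.3]{DG}, and these are holonomic. The image of $H^0(j_!\cM')\to\cM$ is coherent, has nilpotent characteristic variety and restricts to $\cM'$. So $\cM'$ is regular.
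\end{rem}

\begin{rem}
By the Riemann--Hilbert correspondence on the charts, the modules of theorem \ref{thm:main} form a category equivalent to that of the twisted perverse sheaves on $\cB$ with nilpotent micro-support. This category depends on $\kappa$ only through $\exp(2\pi i\kappa)$.
\end{rem}

\begin{ex}
Let $H_1,\dots,H_N$ be global twisted differential operators on $\cB$ whose principal symbols have their common zeros in $\Nilp$. For all complex numbers $c_i$, the system $(H_i-c_i)u=0$ is regular holonomic. This applies to the parabolic quantum Hitchin systems, for instance to those of \cite{EFK}. More generally, the regularity expected in \cite{FAE} holds for every coherent tamely ramified eigensheaf with nilpotent characteristic variety. We do not discuss here whether all eigensheaves satisfy this last condition.
\end{ex}

\section{A counterexample}

In theorem \ref{thm:max}, the number $s$ must bound the orders of all the components through the point. We show that the size of a component of smaller order may blow up, and that corollary \ref{cor:group} cannot be applied to one component at a time.

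Let $X=\C^2$, with coordinates $(x,y)$ and dual coordinates $(\xi,\eta)$. Let $\cM$ be the holonomic module generated by $u=\exp(1/xy)$. We have
\begin{equation}\label{equ:ex}
(xD_x-yD_y)u=0,\qquad(x^2yD_x+1)u=0 .
\end{equation}
So its characteristic variety is contained in the union of the zero section, the conormal bundles to the two axes, and $\gL_0=T^*_{\{0\}}X$. It contains $\gL_1=\{x=0,\ \eta=0\}$, because $\cM$ is not $\cO$-coherent at the points of $\{x=0\}$.

\begin{prop}
\
\begin{enumerate}
\item The component $\gL_1$ has order $1/2$, and $h_{1/2}=|\xi/y|^{1/2}$ on it. This function is unbounded near $(0,0;dx)$.
\item The variety $\gL_0$ is a component of order $2/3$, and $h_{2/3}=2|\xi\eta|^{1/3}$ on it.
\end{enumerate}
\end{prop}

\begin{proof}
On $\gL_1$, where $y\xi\ne0$, we take $\vt=-xD_x$. The bimodule $\cJ$ is generated by $1$, $\vt$ and $D_y$. The first equation of (\ref{equ:ex}), and the second one multiplied by $D_x$, give
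$$D_yu=-y^{-1}\vt u,\qquad(\vt^2-\vt)u=-y^{-1}D_xu .$$
So $u$ in degree $0$ and $\vt u$ in degree $1/2$ generate a $\frac12$-filtration, for which $\Theta^2=-\xi/y$. This proves point 1.

Theorem \ref{thm:max} now shows that another component passes through $(0,0;dx)$, and this can only be $\gL_0$. Where $\xi\eta\ne0$, the bimodule $\cJ$ is generated by $1$, $w=xD_x$ and $yD_y$, and we take $\vt=-xD_x-yD_y$. Then $\vt u=-2wu$. The second equation of (\ref{equ:ex}), multiplied by $D_xD_y$, gives
$$(w+1)^2w\,u=-D_xD_y\,u .$$
So $u$, $wu$ and $w^2u$, in degrees $0$, $2/3$ and $4/3$, generate a $\frac23$-filtration, for which $\Theta^3=8\xi\eta$.
\end{proof}

The module $\cM$ is invariant under the action $(x,y)\mapsto(cx,c^{-1}y)$ of $\C^*$. On $\gL_1$ this action is $(y,\xi)\mapsto(c^{-1}y,c^{-1}\xi)$, so the closure of every orbit in $\gL_1$ meets the zero section. Yet $\cM$ is irregular along $\gL_1$. The hypothesis of corollary \ref{cor:group} fails only on $\gL_0$, which carries the invariant function $\xi\eta$.

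\end{document}
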